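\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Restriction of unitary representations of $U(p,q)$]
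{A character formula for the restriction of unitary representations
of $U(p,q)$ to $U(p-1,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any irreducible unitary representation of $U(p,q)$ with real
infinitesimal character. We determine the discrete and the continuous
spectrum of its restriction to $U(p-1,q)$ at all regular infinitesimal
characters. The answer is linear in the character of $\pi$, and on standard
modules it is given by an interlacing rule. If no Langlands exponent of $\pi$
is an integer, we obtain the entire direct integral decomposition. The proof
continues the Plancherel expansion of matrix coefficients analytically and
shows that its terms remain projections for non-unitary modules.
\end{abstract}
\maketitle

\section{Introduction}

Our starting point is the paper \cite{SZ} of Speh and Zhang. Following
\cite{SpVe,Zh}, they show that a spherical complementary series of
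$SO_0(n,1;\mathbb F)$, restricted to $SO_0(n-1,1;\mathbb F)$, contains a
finite string of complementary series as direct summands. Behind this lies
the general problem of decomposing the restriction of a non-tempered unitary
representation. By the theorem of Burger and Sarnak \cite{BS}, such
decompositions constrain automorphic spectra.

Much more is now known in real rank one. Further discrete components are
constructed in \cite{MOZ}, and symmetry breaking operators are classified in
\cite{KS1,FW}. Full decompositions are obtained in \cite{MO} from an ordinary
differential operator, and by Weiske \cite{We1,We2} from the analytic
continuation of a Plancherel formula. For
$$G=U(p,q),\qquad H=U(p-1,q)$$
in arbitrary rank, the tempered case is governed by the local
Gan--Gross--Prasad conjecture \cite{GGP}, proved in \cite{He,BP,X}. For
non-tempered representations the results that we know of concern special
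families, such as discretely decomposable restrictions \cite{Ko} and discrete
series of symmetric spaces \cite{OS,KS2}.

Here we treat all irreducible unitary representations $\pi$ of $G$ with real
infinitesimal character, and we show that the branching law is a
\emph{linear} function of the character of $\pi$. Write $[a,b]$ for the
character $z^a\bar z^{-b}$ of $\C^\times$, where $a+b\in\Z$. If $a>b$, a
\emph{chain} in $[a,b]$ is a set of characters $[x_1,y_1],\dots,[x_l,y_l]$,
$l\ge0$, with
\begin{equation}\label{chain}
b<y_1<x_1<y_2<\dots<y_l<x_l<a,\qquad
x_i\in a+\half+\Z,\quad y_i\in b+\half+\Z .
\end{equation}
For a standard module with tempered part $\pi_0$ put
\begin{equation}\label{rule}
\cR_d\bigl([a_1,b_1]\times\dots\times[a_k,b_k]\rtimes\pi_0\bigr)
=\sum_{C,\delta}m(\pi_0,\delta)\,[\tau_C\rtimes\delta].
\end{equation}
Here $C$ is the union of one chain in each $[a_i,b_i]$, $\tau_C$ is the
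corresponding principal series of $GL_{|C|}(\C)$, $\delta$ runs through the
discrete series of $U(p-1-d-|C|,q-d-|C|)$, and $m(\pi_0,\delta)\in\{0,1\}$ is
the tempered Gan--Gross--Prasad multiplicity. Extend $\cR_d$ linearly; the
coefficients of $\pi$ in the basis of standard modules are given by the
Kazhdan--Lusztig--Vogan algorithm \cite{V2}. We prove that
$$
\pi|_H\quad\text{and}\quad
\bigoplus_d\int^\oplus\eta_1\times\dots\times\eta_d\rtimes\cR_d(\pi)\,d\eta
\qquad(\eta_j\text{ unitary characters})
$$
agree at all infinitesimal characters with no repeated coordinate in
$\half\Z$, in particular at all regular ones. If no Langlands exponent
$a_i-b_i$ of $\pi$ is an integer, this is all of $\pi|_H$. Theorem
\ref{main} contains the exact formulation. When there are integer exponents,
further components with singular infinitesimal character may occur, and we do
not determine them.

No classification of the unitary dual is used. The discrete components of
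\cite{SZ} for $\mathbb F=\C$ correspond to chains of length one. Longer
chains appear only in higher rank: one non-tempered exponent of $\pi$ can
produce components with several.

The proof has two parts. We first continue the Plancherel expansion on $H$ of
the matrix coefficients of a principal series of $G$, and find that the
residues cancel except for those indexed by chains. For a unitary module the
terms of the expansion are spectral projections. The main point is that they
remain idempotent, in a regularized sense, for non-unitary modules, where
there is no invariant Hilbert space. Their ranks are therefore additive in
exact sequences and constant in families, and this gives the linearity.

Contour shifts of this kind are used in \cite{We1,We2} and, for Berezin
kernels of higher rank, in \cite{N}. Gaining decay by applying an element of
the center of the enveloping algebra is a device familiar from \cite{KR}.
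Smoothing a generalized matrix coefficient in order to recognize it as
spectral goes back, in the tempered case, to Waldspurger and to
\cite{SaV,BP}.

\section{Induced representations of unitary groups and the tempered branching
law}

We set up notation and list the known results that will be used. Let $p\ge1$,
$n=p+q-1$ and $r=\min(p-1,q)$. Let $K\supset K_H$ be maximal compact
subgroups of $G\supset H$, and put $G_k=U(p-k,q-k)$, $H_k=U(p-1-k,q-k)$. We
write elements of a maximal split torus of $H$ as
$\gamma=(\gamma_1,\dots,\gamma_r)$; they act on $\C^{p+q}$ with eigenvalues
$\gamma_j^{\pm1}$ and $1$. Call $\gamma$ dominant if
$\gamma_1\ge\dots\ge\gamma_r\ge\gamma_{r+1}:=1$. Define $\omega_k$ by
$e^{t\omega_k}=(e^t,\dots,e^t,1,\dots,1)$, with $k$ entries $e^t$, and let
$\rho_k$ be the value at $\omega_k$ of the half sum $\rho$ of the positive
roots of $H$. Let $P_k=L_kN_k\subset G$ be the parabolic subgroup for which
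$\fn_k$ is the sum of the \emph{negative} eigenspaces of $\ad\omega_k$, so
that $L_k=GL_k(\C)\times G_k$. The symbols $\times$ and $\rtimes$ denote
normalized induction, always from parabolic subgroups whose unipotent radical
is contracted by dominant elements. We write $\|g\|$ for the operator norm,
and $\Xi,\Xi_k$ for Harish-Chandra's functions on $H,H_k$.

We call $\chi=[x,y]$ a \emph{block}, with \emph{coordinates} $x,y$,
\emph{exponent} $s(\chi)=x-y$ and \emph{reflection} $\chi^*=[y,x]$. When a
block varies, the integer $x+y$ is kept fixed. The infinitesimal character of
$\chi_1\times\dots\times\chi_k\rtimes\sigma_0$ consists of the coordinates of
the $\chi_i$ and those of $\sigma_0$. For $c\in\C$ let $\cP(c)$ be the
central element of $U(\fh)$ which acts by $\prod_i(c-\lambda_i)$ at
infinitesimal character $\lambda$. We identify $\lambda$ with this polynomial
in $c$. For a unitary representation it is real, and so is a point of $\R^n$.

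The unitary blocks are the $[x,\bar x]$ with $x\in\half\Z+i\R$. Let $\cX_d$
be the space of sets $\eta$ of $d$ unitary blocks with $\im x>0$, with
Lebesgue measure. We also write $\eta$ for their product. For a multiset
$\xi$ of $n-2d$ real numbers, let $S(\xi)\subset\R^n$ be the closed set of
infinitesimal characters consisting of $\xi$ and the coordinates of $d$
unitary blocks. Call a multiset, or a representation with that infinitesimal
character, \emph{semiregular} if no element of $\half\Z$ is repeated in it.
A semiregular $\lambda$ can lie in $S(\xi)$ only if $\xi$ is the multiset of
all its real coordinates.

\medskip
\noindent(a) \emph{Irreducibility} \cite{SpVo,V1}. A principal series
$\tau=[x_1,y_1]\times\dots\times[x_k,y_k]$ is reducible if and only if
$x_i-x_j$ and $y_j-y_i$ are positive integers for some $i,j$. If the exponents
are real and decreasing, its unique irreducible quotient is its generic
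constituent. This is the irreducible principal series obtained by pairing the
$x$'s with the $y$'s anew.

Call $\tau$ and an irreducible representation $\sigma_0$ of $H_k$
\emph{unlinked} if no $x_i$ is congruent modulo $\Z$ to a $y_j$, and no $x_i$
or $y_i$ to a coordinate of $\sigma_0$. Then $\tau_1\rtimes\sigma_0$ is
irreducible for each constituent $\tau_1$ of $\tau$, and the standard
intertwining operator $A$ for $P_k\cap H$ is holomorphic and invertible. On a
fixed $K_H$-type, $A^{\pm1}$ is a rational function of the parameters times a
quotient of Gamma functions \cite[Theorem 2.1]{Ar}. It has polynomial growth
in vertical strips away from its poles.

For almost all $\eta\in\cX_d$, the map $\sigma\mapsto\eta\rtimes\sigma$ sends
irreducible representations of $H_d$ with real infinitesimal character
injectively to irreducible representations of $H$, and $\sigma$ is unitary if
and only if $\eta\rtimes\sigma$ is \cite[Theorem 16.10]{Kn}.

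\medskip
\noindent(b) \emph{Matrix coefficients.} Let $\sigma=\tau\rtimes\sigma_0$
with $\sigma_0$ tempered, and let $s_1,\dots,s_k$ be the exponents of $\tau$.
By \cite{CHH} and integration over $K_H$,
\begin{equation}\label{growth}
|\la\sigma(h)u,u'\ra|\le\Xi(h)\|h\|^{\theta}\,\|u\|\,\|u'\|,\qquad
\theta=\sum|\re s_j|,
\end{equation}
for a fixed Sobolev norm on $K_H$.

For a function $F$ on $H$, for $k_1,k_2\in K_H$ and for $l\in L_k\cap H$, let
$\cE_\beta F(k_1,l,k_2)$ be the coefficient of $e^{t\beta}$ in the asymptotic
expansion of $F(k_1e^{t\omega_k}lk_2)$ as $t\to\infty$. We omit $k_1,k_2$
when they are $1$. If $\re s_1\ge\dots\ge\re s_k>0$ and
$\beta=\sum s_j-\rho_k$, Langlands' limit formula reads
\begin{equation}\label{limit}
\lim_{t\to\infty}e^{-t\beta}\la\sigma(e^{t\omega_k}l)u,u'\ra
=\la l\cdot u(1),(Au')(1)\ra ,
\end{equation}
and the expression under the limit is bounded uniformly in $\sigma_0$. The
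usual proof \cite[5.3.4]{W} applies to the direction $\omega_k$, since the
integrand on the opposite unipotent radical is dominated by the integrable
function $e^{-\la\rho+\varepsilon\omega_k,H(\bar n)\ra}$.

Consider finitely many such $\tau$, with the same $\beta$ and unlinked with
$\sigma_0$. Then $\cE_\beta$ is injective on the span of the $K_H$-finite
coefficients of the $\tau\rtimes\sigma_0$. Indeed its kernel is a
sub-bimodule, and by \eqref{limit} it does not contain the coefficients of any
irreducible $\tau_1\rtimes\sigma_0$.

\medskip
\noindent(c) \emph{The Plancherel formula} \cite{HC}. For a Schwartz function
$F$ on $H$ put $\widehat F(\sigma)=\int_HF(h)\sigma(h^{-1})dh$. Then
\begin{equation}\label{planch}
F(h)=\sum_{d,\delta}\int_{\cX_d}\Phi(\eta\rtimes\delta)(h)\,d\eta,\qquad
\Phi(\sigma)(h)=\tr\bigl(\sigma(h)\widehat F(\sigma)\bigr)\mu(\sigma),
\end{equation}
where $\delta$ runs through the discrete series of $H_d$. Up to a constant,
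$\mu(\sigma)$ is the product of $\prod_{i<j}(\lambda_i-\lambda_j)$ and one
factor $\tan$ or $\cot$ of $\pi s(\eta_j)/2$ for each $j$. It is meromorphic
in the exponents, with poles only at $s(\eta_j)\in\Z\setminus\{0\}$. For
$K_H$-finite $F$, only finitely many $\delta$ and components of $\cX_d$
contribute.

\begin{theorem}[{\cite{SuZ}, \cite[Theorem 7.2.1, \S7.4, Theorem 12.4.1]{BP}}]
\label{temp}
Let $\pi=\chi_1\times\dots\times\chi_k\rtimes\pi_0$ and
$\sigma=\eta\rtimes\delta$ be irreducible, with all blocks unitary, $\pi_0$
tempered and $\delta$ in the discrete series. Then
$$m(\pi_0,\delta):=\dim\Hom_H(\pi^\infty,\sigma^\infty)$$
is $0$ or $1$. It is the multiplicity of the Bessel model of $\pi_0$ and
$\delta^\vee$, and so depends only on $\pi_0$ and $\delta$. It is $1$ if and
only if $\widehat F(\sigma)\neq0$ for some matrix coefficient $F$ of $\pi$.
For given $\pi_0$ it is $1$ for at most one $\delta$ of each infinitesimal
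character.
\end{theorem}

The value of $m(\pi_0,\delta)$ is given explicitly by the signs in
\cite{GGP,X}.

\section{Analytic continuation of the Plancherel expansion.
The appearance of chains}

Let $R=\min(p,q)$ and consider the Harish-Chandra modules
$$I=I_\nu=\chi_1\times\dots\times\chi_R\rtimes\pi_c,\qquad \nu_i=s(\chi_i),$$
in the compact picture, where $\pi_c$ is an irreducible representation of the
compact group $G_R$. \emph{Generic} means outside a countable union of proper
analytic subsets, which we enlarge as needed. In particular
$1,\nu_1,\dots,\nu_R$ are linearly independent over $\mathbb Q$ for generic
$\nu$. We put $F_{v,w}(h)=\la hv,w\ra$ for $h\in H$.

The \emph{descendants} of $[a,b]$ are the blocks
$$[a-\half-i,\ b+\half+j],\qquad i,j\in\Z_{\ge0}.$$
The descendants of $\chi_i$ and of $\chi_i^*$ are said to have \emph{class}
$i$.

Let $\nu$ be generic and $1\le k\le r$. Let $J$ be a choice of $k$ of the
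blocks $\chi_i$, each possibly reflected, and let $\tau_J$ be their product.
Then $I\cong\tau_J\rtimes I_J$, where $I_J$ is the principal series of $G_k$
formed with the other blocks. Let $T_J$ be the $\fg$-module of Taylor series
at $1$ of sections in this model. Filter the sections by their order of
vanishing along $P_kH$. The normal space is $\C^k$, and the modular characters
of $P_k$ and $P_k\cap H$ differ by $|\det|^{-2}$. After refinement, the graded
pieces are therefore the $H$-modules
\begin{equation}\label{pieces}
\tau\rtimes (I_J|_{H_k}),
\end{equation}
where $\tau$ runs once through the products of one descendant of each block of
$\tau_J$. If $c$ is a coordinate of $\tau$, then $\cP(c)$ annihilates
\eqref{pieces}.

\begin{lemma}\label{jacquet}
Let $\nu$ be generic.
\begin{enumerate}
\item $\varprojlim_M I/\fn_k^MI=\bigoplus_JT_J$.
\item For each $M$ there is a finite set of products $\tau$ of $k$
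descendants of distinct classes with the following property. For any choice of
a coordinate $c_\tau$ of each $\tau$, the element $\prod_\tau\cP(c_\tau)$
maps $I$ into $\fn_k^MI$.
\item For $v\in I$ and smooth $w$, the function $\cE_\beta F_{v,w}(l)$ depends
only on the component $v_\beta\in\bigoplus T_J$ of $\omega_k$-weight $\beta$.
For $K$-finite $w$ it equals $\la lv_\beta,w_\beta\ra$, and every
$K\cap L_k$-finite functional on the weight space occurs as some $w_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $T_J$ are completions of irreducible generalized Verma modules, and their
weights lie in the distinct cosets $\sum_{i\in J}\pm\nu_i+\Z$. So the natural
map from left to right in (1) is onto. Both sides have the same character, by
\cite[Theorem 3.6]{HS} and the formula for induced characters. This proves
(1). The weight spaces of $T_J$ at distance more than $2M$ from the top lie in
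$\fn_k^MT_J$, and the other weights meet only finitely many pieces
\eqref{pieces}. This gives (2). The first two assertions of (3) are Casselman's
asymptotic expansion \cite[4.4]{W}. If $w$ is smooth and supported in the open
cell $P_k\bar N_k$, Taylor's formula gives
$$\cE_\beta F_{v,w}(l)=\int_{\bar N_k}\la(lv_\beta)(\bar n),w(\bar n)\ra\,d\bar n .$$
As $\cE_\beta F_{v,w}$ is continuous in $w$, the $w_\beta$ have no common zero
other than $0$. They form a submodule of the admissible dual, hence all of it.
\end{proof}

For fixed $v$, an identity $zv=\sum X_1\cdots X_Mv'$ with $X_i\in\fn_k$, as in
(2), is a linear system for the $v'$ with coefficients polynomial in $\nu$. It
is solvable in one fixed finite dimensional space for a Zariski dense set of
$\nu$. Thus \emph{the $v'$ can be taken rational in $\nu$}, and estimates
derived from such identities are locally uniform off a hypersurface.

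\begin{proposition}\label{mero}
Let $v\in I$, let $w$ be smooth, and let
$\sigma=\eta_1\times\dots\times\eta_d\rtimes\delta$. Then
$\widehat F_{v,w}(\sigma)$ extends meromorphically to all $\nu$ and all
exponents $s(\eta_j)$. Apart from hyperplanes $\nu_i\in\Z$, its only poles are
simple poles where some $\eta_j$ or $\eta_j^*$ is a descendant. Locally in
$\nu$, in any vertical strip, its product with a suitable polynomial is
holomorphic, rapidly decreasing, and bounded by a Sobolev norm of $w$.
\end{proposition}

\begin{proof}
For $\re\nu$ small we have $|F_{v,w}(h)|\ll\Xi(h)\|h\|^{-1/2}$, so the integral
converges for $\sigma$ close to tempered. Let $z$ be the product over all $k$
of the elements in Lemma \ref{jacquet}(2). A dominant $\gamma$ has
$\gamma_k/\gamma_{k+1}\ge\|\gamma\|^{1/r}$ for some $k$. Moving the factors
from $\fn_k$ across $\gamma$ onto $w$ gives
$$|F_{zv,w}(h)|\ll\|h\|^{C-M/r},$$
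with $C$ independent of $M$. This is locally uniform in $\nu$ off a
hypersurface, hence everywhere by the maximum principle. Now
$\widehat F_{v,w}(\sigma)=\widehat F_{zv,w}(\sigma)/z(\sigma)$ gives the
continuation to any strip. Applying powers of the Casimir element to $v$ gives
the rapid decrease.

The zeros of $z(\sigma)$ which involve $\eta_j$ are hyperplanes
$\eta_j=\chi$, where the block $\chi$ has a coordinate $c_\tau$. Given $\chi$,
we can choose every $c_\tau$ different from both coordinates of $\chi$, unless
$\tau$ is the single block $\chi$ or $\chi^*$. At most one of these two is a
descendant. So the pole is absent or simple, as asserted.
\end{proof}

Let now $w$ be smooth and $K_H$-finite, and define $\Phi$ by \eqref{planch}
for $F=F_{v,w}$. Starting from imaginary $\nu$ with distinct non-zero
$|\im\nu_i|$, move $\re\nu$. The moving poles of $\Phi$ each involve a single
$\eta_j$, so the contours can be deformed one variable at a time. A descendant
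and its reflection cross the unitary axis together, and contribute equally by
the symmetry of $\Phi$. For generic $\nu$ with all $\re\nu_i\notin\Z$ we get
\begin{equation}\label{residue}
F_{v,w}=\sum_C\sum_{d,\delta}\int_{\cX_d}\Phi_C(\eta\rtimes\delta)\,d\eta .
\end{equation}
Here $C$ runs through the sets of descendants with $\re s>0$, and
$\Phi_C(\sigma_0)$ is the iterated residue of $\Phi$ at
$\tau_C\rtimes\sigma_0$, times a non-zero constant depending only on $|C|$. It
is a matrix coefficient of $\tau_C\rtimes\sigma_0$, meromorphic in
$(\sigma_0,\nu)$. It vanishes if two blocks of $C$ share a coordinate, because
$\mu$ does.

\begin{lemma}\label{exchange}
Let $[x,y],[x',y']\in C$ be descendants of the same block, with $x\ne x'$ and
$y\neq y'$. Replacing them by $[x,y'],[x',y]$ changes the sign of $\Phi_C$.
\end{lemma}

\begin{proof}
By taking further residues, it suffices to treat $C=\{[x,y],[x',y']\}$ and
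$C'=\{[x,y'],[x',y]\}$. We may suppose that these descend from $\chi_i$, that
$\re\nu_i$ is large and that $\sigma_0$ is tempered. Let $z=\prod\cP(c)$,
where $c$ runs through the coordinates of the descendants with $\re s>0$,
except $x,x',y,y'$. In \eqref{residue} for $F_{zv,w}$ there remain $C$, $C'$
and sets of at most one block.

Apply $\cE_\beta$ with $k=2$ and $\beta=x+x'-y-y'-\rho_2$. Since
$\beta\in2\nu_i+\Z$ is not a weight of any $T_J$, the left side gives $0$. By
\eqref{growth} the sets of at most one block give $0$. By dominated
convergence,
$$
\sum_{d,\delta}\int_{\cX_d}z(\tau_C\times\eta\rtimes\delta)\,
\cE_\beta(\Phi_C+\Phi_{C'})(\eta\rtimes\delta)\,d\eta=0 .
$$
This is an expansion in tempered matrix coefficients of $H_2$, so the
integrand vanishes. The injectivity of $\cE_\beta$ in \S2(b) gives
$\Phi_C+\Phi_{C'}=0$.
\end{proof}

A \emph{system of chains} is a union of one chain for each $i$, taken in
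whichever of $\chi_i,\chi_i^*$ has $\re s>0$. For complex $\nu$ the
inequalities \eqref{chain} refer to real parts.

\begin{corollary}\label{chains}
Formula \eqref{residue} remains true if $C$ runs only through the systems of
chains.
\end{corollary}

\begin{proof}
Fix the coordinates $x_1<\dots<x_l$ and $y_1<\dots<y_l$ in one class. By Lemma
\ref{exchange}, the sum over their pairings with positive exponents is the
term of $\{[x_i,y_i]\}$ times $\det(1_{x_i>y_j})$. Row $i$ of this matrix
consists of $n_i$ ones followed by zeros, with $n_1\le\dots\le n_l$. The
determinant is $1$ if $n_i=i$ for all $i$, which is \eqref{chain}, and is $0$
otherwise.
\end{proof}

We put $B_{C,\sigma_0}(v,w)=\Phi_C(\sigma_0)(1)$. This is an $H$-invariant
bilinear form. If one argument is $K$-finite, it is continuous in the other on
smooth vectors.

\section{An estimate for smoothed distribution vectors}

Fix an even, $\Ad K$-invariant function $\varphi\in C_c^\infty(\fg)$ with small
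support and integral $1$. For $T\ge2$ let
$$\varphi_T=\int_\fg\varphi(X)\exp(X/T)\,dX .$$
This operator maps distribution vectors to smooth vectors.

A distribution vector $f'$ of $I^\vee$ has \emph{growth} $\theta'$ if it is a
finite sum of functionals $y\mapsto\la\ell y,u\ra$. Here
$\ell:I^\infty\to\sigma^\infty$ is a continuous $H$-map, $u$ is $K_H$-finite,
and $\sigma$ satisfies \eqref{growth} with exponent $\theta'$. A distribution
vector $f$ of $I$ has \emph{gain} $\theta$ if, for every $\theta'$ and every
$f'$ of growth $\theta'$,
$$|\la\varphi_Tf,f'\ra|\ll T^{\theta'-\theta}(\log T)^{O(1)}.$$
We use the same words with $I$ and $I^\vee$ interchanged. A vector is
\emph{balanced} if it has growth $\theta$ and gain $\theta$ for the same
$\theta$. If $f$ and $f'$ are both balanced, the gain of the one with the
larger $\theta$ shows that
\begin{equation}\label{polylog}
|\la\varphi_Tf,f'\ra|\ll(\log T)^{O(1)} .
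\end{equation}

In the next lemma we allow $k=0$, with $\beta=\rho_0=0$ and $\cE_\beta F=F$.

\begin{lemma}\label{key}
Let $\nu$ be generic, let $f'$ have growth $\theta'$, and let $N>0$. If $M$ is
large enough and the central element $z\in U(\fh)$ satisfies
$zI\subset\fn_j^MI$ for all $j>k$, then for $v\in zI$ and $h\in H_k$
$$
|\cE_\beta F_{v,\varphi_Tf'}(h)|\ll T^{\theta'-\re\beta-\rho_k}
(\log T)^{O(1)}\,\Xi_k(h)\,(1+\|h\|/T)^{-N}.
$$
\end{lemma}

\begin{proof}
Let $f'(y)=\la\ell y,u\ra$. Write a dominant $\gamma$ as $\gamma'\gamma''$ with
$\gamma'_i=\min(\gamma_i,T)$. For $X$ in the support of $\varphi$ write
$\exp(X/T)=h_1\exp Y$, where $h_1\in H$ is bounded, $Y\in\fh^\perp$ and
$|Y|\ll1/T$. The eigenvalues of $\Ad\gamma'$ on $\fh^\perp$ are
$(\gamma_i')^{\pm1}$ and $1$, so $Y'=\Ad(\gamma')^{-1}Y$ is bounded. For
$y\in I$ we have
$$
\la\exp(X/T)\gamma y,f'\ra
=\la\sigma(\gamma')\,\ell(\exp(Y')\gamma''y),\ h_1^{-1}u\ra ,
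$$
and hence
\begin{equation}\label{crude}
|F_{y,\varphi_Tf'}(\gamma)|\ll\Xi(\gamma')\,T^{\theta'}\|\gamma''\|^{C}.
\end{equation}
The exponent $C$ depends only on $\nu$ and the order of continuity of $\ell$.
The bound holds uniformly for $\varphi$ in a bounded set of test functions.

If $y\in\fn_j^MI$, the bound \eqref{crude} improves by the factor
$(\gamma''_{j+1}/\gamma''_j)^M$. To see this we may assume $\gamma_j\ge T$.
Move a root vector $X\in\fn_j$ across $\gamma$. If $X\in\fh^\perp$, this
produces a factor at most $1/\gamma_j$, and absorbing $X$ into $\varphi_T$
costs a factor $T$. If $X\in\fh$, it produces a factor at most
$\gamma_{j+1}/\gamma_j$ at no cost: the commutator $[X,\varphi_T]$ is an
operator of the same type as $\varphi_T$, and $X$ passes through $\ell$ onto
$u$. Both $T/\gamma_j$ and $\gamma_{j+1}/\gamma_j$ are at most
$\gamma''_{j+1}/\gamma''_j$, which proves the claim.

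For some $j$ this ratio is at most $\|\gamma''\|^{-1/r}$. This settles the case
$k=0$. Let $k\ge1$. By $K_H$-finiteness we may take $h$ dominant. Apply to $v$
the polynomial in $\omega_k$ which projects $I/\fn_k^MI$ onto the weight
$\beta$. We get $v'\in zI$ with $(\omega_k-\beta)v'\in\fn_k^MI$, and the
function
$$g(t)=e^{-t\beta}F_{v',\varphi_Tf'}(e^{t\omega_k}h)$$
tends to $\cE_\beta F_{v,\varphi_Tf'}(h)$. Its derivative is the same
expression for the vector $(\omega_k-\beta)v'$, which lies in $\fn_j^MI$ for
all $j\ge k$.

Put $e^{t_0}=\max(T,\|h\|)$ and $\gamma=e^{t\omega_k}h$ with $t\ge t_0$. Then
$\gamma_1''=\dots=\gamma_k''=e^t/T$. So the smallest ratio
$\gamma''_{j+1}/\gamma''_j$ occurs at some $j\ge k$, and at $t=t_0$ only the
ratios with $j>k$ can differ from $1$. Also
$$\Xi(\gamma')\ll T^{-\rho_k}(\log T)^{O(1)}\Xi_k(h)(e^t/T)^{O(1)}.$$
Thus $g(t_0)$, and $g'(t)$ for $t\ge t_0$, are bounded by
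$$
T^{\theta'-\re\beta-\rho_k}(\log T)^{O(1)}\,\Xi_k(h)\,(e^t/T)^{C'-M/r},
$$
with $C'$ independent of $M$. Integration in $t$ completes the proof.
\end{proof}

\begin{proposition}\label{balanced}
Let $\nu$ be generic, let $C$ be a system of chains, and let
$\sigma_0=\eta\rtimes\delta$ with $\eta\in\cX_d$. For $K$-finite $v$ and $w$,
the vectors $B_{C,\sigma_0}(v,\cdot)$ and $B_{C,\sigma_0}(\cdot,w)$ are
balanced. For real $\nu$ the constants grow polynomially in $\eta$. For $\eta$
in a compact set and $\im\nu$ small, they are locally uniform in $\nu$ off a
hypersurface.
\end{proposition}

\begin{proof}
By symmetry we treat the first vector. It has growth
$\theta=\sum_{\chi\in C}\re s(\chi)$, because it is the trace of a residue of
$\widehat F_{v,\cdot}$ at $\tau_C\rtimes\sigma_0$.

To find its gain we pair the coordinates differently. Replace each non-empty
chain by its hull $[x_l,y_1]$ and its gaps $[x_i,y_{i+1}]$, $i<l$. Let $C_0$
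be the set of hulls and $C_1$ the set of gaps. The gaps have negative
exponents, and
\begin{equation}\label{theta}
\theta=\sum_{\chi\in C_0}\re s(\chi)-\sum_{\chi\in C_1}|\re s(\chi)| .
\end{equation}
By Lemma \ref{exchange}, $B_{C,\sigma_0}$ is a constant times the residue of
$B_{C_0,\sigma_1}$ at $\sigma_1=\tau_{C_1}\rtimes\sigma_0$.

Put $k=|C_0|$ and $\beta=\sum_{C_0}s(\chi)-\rho_k$, and take $w=\varphi_Tf'$.
The blocks of $C_0$ have distinct classes. So there is a product $z$ of
factors $\cP(c)$, where each $c$ is a coordinate of a descendant but not of
$C_0$, which satisfies the hypothesis of Lemma \ref{key} and kills all terms of
\eqref{residue} not indexed by subsets of $C_0$. Proper subsets do not
contribute to $\cE_\beta$, by \eqref{growth}. Hence
$$
\cE_\beta F_{zv,w}=\int z(\tau_{C_0}\rtimes\sigma_1)\,
\cE_\beta\Phi_{C_0}(\sigma_1)\,d\sigma_1 ,
$$
integrated over tempered $\sigma_1$. This is the Plancherel expansion on $H_k$
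of the left side, which decreases rapidly by Lemma \ref{key}.

By \eqref{limit} and the irreducibility of $\tau_{C_0}$, we recover
$\Phi_{C_0}(\sigma_1)$ from $\cE_\beta\Phi_{C_0}(\sigma_1)$ by taking finitely
many $K_H$-translates and $GL_k(\C)$-derivatives and inverting $A$. Thus there
is a finite sum
\begin{equation}\label{recover}
B_{C_0,\sigma_1}(v,w)=\sum_ic_i(\sigma_1)\int_{H_k}
\cE_\beta F_{zv_i,k_iw}(h)\,\la\sigma_1(h^{-1})u_i,u_i'\ra\,dh ,
\end{equation}
with $v_i\in I$ and $k_i\in K_H$. Each $c_i$ is a combination of entries of
$A^{-1}$, multiplied by the Plancherel density of $H_k$ and divided by
$z(\tau_{C_0}\rtimes\sigma_1)$. For $N$ large, \eqref{recover} continues
meromorphically to the point $\tau_{C_1}\rtimes\sigma_0$. By \S2(a), the poles
of $c_i$ through that point lie on the hyperplanes where one of the gap
exponents is fixed.

Compute the residue by Cauchy's formula on circles of radius $1/\log T$. There
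$c_i\ll(\log T)^{O(1)}$, and $\sigma_1$ satisfies \eqref{growth} with exponent
$\kappa=\sum_{C_1}|\re s(\chi)|+O(1/\log T)$. Since
$$
\int_{H_k}\Xi_k(h)^2\|h\|^{\kappa}(1+\|h\|/T)^{-N}dh\ll T^\kappa(\log T)^{O(1)},
$$
Lemma \ref{key} and \eqref{theta} give the gain $\theta$.

The constants are controlled by the $c_i$, by the bounds of Proposition
\ref{mero}, by finitely many derivatives of the vectors $u$, and by vectors
rational in $\nu$. This gives the assertions on uniformity.
\end{proof}

We shall localize in the infinitesimal character. Let $p_1,\dots,p_n$ be the
coordinates on $\R^n$ and let $\Omega=\sum\lambda_i^2$. Let $\cA$ be the
algebra, without unit, generated by the components of
$$\Theta=(e^\Omega,p_1e^\Omega,\dots,p_ne^\Omega).$$
On a fixed $K_H$-type, $\Omega$ differs by a constant from an elliptic
Laplacian on $H$. So $\cA$ acts on the $K_H$-finite vectors of any Banach
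representation, by convolution with derivatives of heat kernels. An element
$\psi\in\cA$ acts by $\psi(\lambda)$ at infinitesimal character $\lambda$.

Let $Y\subset\R^n$ be the set where all $|\re\lambda_i|$ are at most a large
constant. Then $\Theta$ embeds $\R^n$ in a half space, and all its derivatives
are bounded on $Y$. Given $\psi\in C_c^\infty(\R^n)$, write
$\psi=e^\Omega\,g\circ\Theta$ with $g\in C_c^\infty(\R^{n+1})$, and truncate
the Chebyshev expansion of $g$ on a large cube at degree $j$. This gives
$\psi_j\in\cA$ such that, for all $\alpha$ and $N$,
\begin{equation}\label{approx}
|\partial^\alpha(\psi_j-\psi)|\ll j^{-N}e^{\Omega/2}\ \text{ on }Y,
\qquad \|\psi_jv\|\ll e^{O(j)} ,
\end{equation}
where $v\in I$ and the norm is any Sobolev norm.

\begin{proposition}\label{reproduce}
Let $\nu$ be real and generic, $v\in I$ and $\psi\in C_c^\infty(\R^n)$. Let
$f'$ be a balanced vector whose maps $\ell$ go to representations of
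infinitesimal character $\lambda\in\R^n$. Then for every $N$
$$
\sum_{C,d,\delta}\int_{\cX_d}\psi(\tau_C\times\eta\rtimes\delta)\,
B_{C,\eta\rtimes\delta}(v,\varphi_Tf')\,d\eta
=\psi(\lambda)\la v,f'\ra+O\bigl((\log T)^{-N}\bigr),
$$
where $C$ runs through the systems of chains.
\end{proposition}

\begin{proof}
Take $j=\lfloor\varepsilon\log T\rfloor$. By \eqref{polylog}, Proposition
\ref{balanced} and \eqref{approx}, replacing $\psi$ by $\psi_j$ changes both
sides by an admissible error. By Corollary \ref{chains} the left side then
becomes
$$\la\varphi_T\psi_jv,f'\ra=\la\psi_jv,f'\ra+O(e^{O(j)}/T).$$
The first term is $\psi_j(\lambda)\la v,f'\ra$, and the error is
$O(T^{-1/2})$ for small $\varepsilon$.
\end{proof}

As a first application we decide which residues are non-zero. For a bilinear
form $B$ we write $\ker B$ for its kernel in the first variable.

\begin{proposition}\label{generic}
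Let $\nu$ be real and generic, let $C$ be a system of chains, and let
$\eta\in\cX_d$ be generic. Then $I/\ker B_{C,\eta\rtimes\delta}$ is isomorphic
to $\sigma=\tau_C\times\eta\rtimes\delta$ if $m(\pi_c,\delta)=1$, and is zero
otherwise.
\end{proposition}

\begin{proof}
By \S2(a), $\sigma$ is irreducible, so the quotient is a multiple of $\sigma$.
By Theorem \ref{temp} and analytic continuation, the rank of the form
$\Phi(\sigma')(1)$ on a $K_H$-isotypic component is at most $m(\pi_c,\delta)$
times the dimension of that component in $\sigma'$. Taking residues at simple
poles does not raise the rank. So the multiplicity is at most
$m(\pi_c,\delta)$.

Let $m(\pi_c,\delta)=1$. We construct a non-zero balanced $f'$ attached to
$\sigma$. Keep $C_0,C_1,k,\beta$ as above, and let $J$ consist of the blocks
from which the hulls descend. Each piece \eqref{pieces} preceding that of
$\tau_{C_0}$ has a coordinate $c_\tau$ lying outside the hull of its class,
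hence not a coordinate of $\sigma$. Let $z_1$ be the product of these
$\cP(c_\tau)$. Applying $z_1$ and passing to the graded piece gives an $H$-map
$$D:I^\infty\to\tau_{C_0}\rtimes I_J^\infty .$$

The representation $\sigma_1=\tau_{C_1}\times\eta\rtimes\delta$ of $H_k$ is
irreducible. Move its exponents along a generic line $\sigma_1(\zeta)$. By
Theorem \ref{temp} and Proposition \ref{mero} for $(G_k,H_k)$, there are
$u',u_0$ such that the maps
$y\mapsto\widehat F_{y,u'}(\sigma_1(\zeta))u_0$ on $I_J^\infty$ are not
identically zero. Their leading Laurent coefficient at $\zeta=0$ is a
surjective $H_k$-map $\ell_0:I_J^\infty\to\sigma_1^\infty$. Composing $D$ with
the map induced by $\ell_0$ gives a map
$I^\infty\to\tau_{C_0}\rtimes\sigma_1$. It is onto, because
$z_1(\sigma)\neq0$. By \S2(a), $\tau_C$ is a quotient of
$\tau_{C_0}\times\tau_{C_1}$. We obtain a surjection
$\ell:I^\infty\to\sigma^\infty$, and we put $f'=\la\ell(\cdot),u\ra$.

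This vector has growth $\theta$. By Lemma \ref{jacquet}(3), the coefficients
on $H_k$ of $(Dy)(1)$ against $K\cap L_k$-finite vectors have the form
$\cE_\beta F_{z_1y,w}$ with $w$ $K$-finite. Hence, for any $z$ as in the
preceding proof, $f'(y)$ is a Laurent coefficient of a finite sum of terms
$$
z(\tau_{C_0}\rtimes\sigma_1(\zeta))^{-1}\int_{H_k}
\cE_\beta F_{zz_1k_iy,w_i}(h)\,\la\sigma_1(\zeta)(h^{-1})u_0,u_i\ra\,dh .
$$
Move $zz_1$ onto $w_i$, and apply Lemma \ref{key} to $I^\vee$ and Cauchy's
formula as before. This shows that $f'$ has gain $\theta$.

Now apply Proposition \ref{reproduce} with $\la v,f'\ra\ne0$, and with $\psi$
supported near the semiregular infinitesimal character of $\sigma$ and equal
to $1$ there. It follows that $B_{C,\eta'\rtimes\delta'}\ne0$ for some $\eta'$
near $\eta$ and some $\delta'$ with the infinitesimal character of $\delta$.
Then $m(\pi_c,\delta')=1$, so $\delta'=\delta$. By analyticity the form is
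non-zero for generic $\eta$.
\end{proof}

\section{Spectral projections at real parameters and their additivity}

Fix an arbitrary real $\nu_0$ and a semiregular multiset $\xi$ of $n-2d$ real
numbers. For $\nu$ near $\nu_0$ and $\eta\in\cX_d$ put
\begin{equation}\label{group}
B_{\xi,\eta}=\sum_{C,\delta}B_{C,\eta\rtimes\delta},
\end{equation}
summed over the systems of chains $C$ and the discrete series $\delta$ whose
coordinates at $\nu_0$ make up $\xi$. An equality $x_i=y_j$ within one class
would give a repeated element of $\half\Z$. So the inequalities in
\eqref{chain} and in the proof of Corollary \ref{chains} are decided at
$\nu_0$, and the index set does not depend on $\nu$.

\begin{proposition}\label{local}
Let $v\in I_{\nu_0}$ and $w\in I_{\nu_0}^\vee$.
\begin{enumerate}
\item There is a unique distribution $D_{v,w}$ on $\R^n$, bounded by finitely
many seminorms $\sup_Ye^{-\Omega/2}|\partial^\alpha\psi|$, such that
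$D_{v,w}(\psi)=\la\psi v,w\ra$ for $\psi\in\cA$. It is supported on finitely
many of the sets $S(\xi')$.
\item The form $B_{\xi,\eta}$ is holomorphic at $\nu_0$. If $\psi$ is
supported near a semiregular point of $S(\xi)$, and near $S(\xi)$ depends only
on the non-real coordinates, then
$$D_{v,w}(\psi)=\int_{\cX_d}\psi(\xi,\eta)B_{\xi,\eta}(v,w)\,d\eta .$$
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{approx}. Take $\nu=\nu_0+\zeta\nu_1$, with
$\nu_1$ real and generic and $\zeta>0$ small, and insert $\psi\in\cA$ in
\eqref{residue}. By the proof of Proposition \ref{mero}, $\Phi$ is a
holomorphic rapidly decreasing function, times a meromorphic function of
$\zeta$, times one explicit meromorphic function of $(s_j,\zeta)$ for each
exponent $s_j$. So \eqref{residue} applies a tensor product of functionals in
one variable to a holomorphic function.

Split each functional into two parts. The first consists of the residues at
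poles which do not tend to $0$ with $\zeta$. Its Laurent coefficients in
$\zeta$ are derivatives of point masses at real points. The second consists of
the integral over $i\R$ and the remaining residues. By partial fractions, it is
a combination, with coefficients meromorphic in $\zeta$, of integrals against
$(s-c(\zeta))^{-l}$ along $i\R$, each indented on a fixed side of $0$. Its
Laurent coefficients are tempered distributions on $i\R$.

Thus each Laurent coefficient of the right side of \eqref{residue} is a
distribution with the bounds and support in (1). The constant term is
$D_{v,w}$. The polar terms vanish by uniqueness, since $\la\psi v,w\ra$ is
entire in $\nu$. For $\psi$ as in (2), only the terms \eqref{group}
contribute, and each Laurent coefficient is the integral of $\psi$ against the
corresponding coefficient of $B_{\xi,\eta}(v,w)$. This proves the formula, and
shows that $B_{\xi,\eta}$ has no pole on generic real lines through $\nu_0$.
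The same holds at all nearby real points, where \eqref{group} is a sum of forms
of the same kind. Since the possible poles lie on real hyperplanes, there are
none.
\end{proof}

By (1) and (2), $B_{\xi,\eta}(v,w)$ depends only on the function $F_{v,w}$ on
$H$. It therefore defines a form on $V\times V^\vee$ for every subquotient $V$
of $I_{\nu_0}$, independent of the realization of $V$. Put
$$Q_{\xi,\eta}(V)=V/\ker B_{\xi,\eta}.$$
This $(\fh,K_H)$-module has generalized infinitesimal character $(\xi,\eta)$.
It is admissible, by Proposition \ref{generic} and semicontinuity of rank, and
so has finite length. By the subrepresentation theorem, it is defined for every
irreducible $V$ with real infinitesimal character.

\begin{corollary}\label{unitary}
Let $\pi$ be irreducible and unitary with real infinitesimal character. The
semiregular part of $\pi|_H$ is
$\bigoplus_{d,\xi}\int^\oplus_{\cX_d}Q_{\xi,\eta}(\pi)\,d\eta$.
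\end{corollary}

\begin{proof}
Decompose $\pi|_H$ over $\R^n$ according to the infinitesimal character. The
irreducible unitary representations containing a given $K_H$-type have
infinitesimal characters in a set $Y$. By uniqueness, the spectral measure of a
pair $v,w$ is $D_{v,w}$. By Proposition \ref{local}, its restriction to the
semiregular part of $S(\xi)$ is $B_{\xi,\eta}(v,w)\,d\eta$. The $K$-finite
vectors are dense in almost every fiber, so the fiber is the completion of
$Q_{\xi,\eta}(\pi)$.
\end{proof}

The next lemma expresses that the forms $B_{\xi,\eta}$ are projections even
when no invariant inner product exists.

\begin{lemma}\label{idem}
Let $v(\eta)$ and $w(\eta)$ be smooth compactly supported functions on $\cX_d$
with values in finite dimensional subspaces of $I$ and $I^\vee$. Put
$$
f=\int B_{\xi,\eta}(v(\eta),\cdot)\,d\eta,\qquad
f'=\int B_{\xi,\eta}(\cdot,w(\eta))\,d\eta .
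$$
Then, uniformly for $\nu$ in a complex neighborhood of $\nu_0$,
$$\lim_{T\to\infty}\la\varphi_Tf,f'\ra=\int B_{\xi,\eta}(v(\eta),w(\eta))\,d\eta .$$
\end{lemma}

\begin{proof}
By linearity let $v(\eta)=\alpha(\eta)v$ and $w(\eta)=\alpha'(\eta)w$. The
difference $g_T(\nu)$ between $\la\varphi_Tf,f'\ra$ and the asserted limit is
holomorphic near $\nu_0$. By Proposition \ref{balanced}, \eqref{polylog} and
the maximum principle, $|g_T|\ll(\log T)^{C}$ on a neighborhood of $\nu_0$.

For real generic $\nu$, apply Proposition \ref{reproduce} to the summands of
$B_{\xi,\eta'}(\cdot,w)$, with $\psi$ equal to $\alpha$ times a cutoff near
$\xi$ in the real coordinates. Integrating against $\alpha'(\eta')$ gives
$g_T(\nu)=O((\log T)^{-N})$ for every $N$. For each $N$ this bound is uniform
on a set of more than half the measure of a small real cube about $\nu_0$. For
$N$ large, the two constants theorem gives $g_T\to0$ uniformly near $\nu_0$.
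\end{proof}

By the character of an admissible module we mean the traces of the Hecke
algebra of $(\fh,K_H)$ on it.

\begin{proposition}\label{additive}
The following hold for almost all $\eta$.
\begin{enumerate}
\item If $V_1\subset V$ are subquotients of $I_{\nu_0}$, then
$$0\to Q_{\xi,\eta}(V_1)\to Q_{\xi,\eta}(V)\to Q_{\xi,\eta}(V/V_1)\to0$$
is exact.
\item Let $V_\zeta\subset I_{\nu_0+\zeta\nu_1}$, with $\nu_1$ real, be
submodules whose underlying space is independent of $\zeta$. On each
$K_H$-isotypic component the rank of $B_{\xi,\eta}$ on $V_\zeta$ is constant
near $\zeta=0$. The character of $V_\zeta/\ker B_{\xi,\eta}$ tends to that of
$Q_{\xi,\eta}(V_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a $K_H$-isotypic component and write $B=B_{\xi,\eta}$. Its ranks are
bounded and it is analytic in $\eta$. So we may work near a point $\eta_0$
where all ranks in question at $\nu_0$ are maximal.

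(1) Only exactness in the middle needs proof. Let $B(v,V_1^\perp)=0$ and
$B(V_1,w)=0$ at $\eta_0$. By linear algebra it suffices to show that
$B(v,w)=0$. Since the ranks are locally constant, $v$ and $w$ extend to smooth
functions of $\eta$ with the same properties. Multiply them by a cutoff
$\alpha$ and apply Lemma \ref{idem}. The smooth vector $\varphi_Tf$
annihilates $V_1^\perp$, so it lies in the closure of $V_1$, on which $f'$
vanishes. Hence $\int\alpha^2B(v(\eta),w(\eta))\,d\eta=0$ for every $\alpha$,
as required.

(2) Choose $v_i,w_i$ such that $(B(v_i,w_j))$ is an invertible matrix of
maximal size at $(\eta_0,0)$. For $K$-finite $v$ and $w$, subtract combinations
of the $v_i$ and of the $w_i$ to obtain vectors $v^\sharp,w^\sharp$, analytic
in $(\eta,\zeta)$, with $B(v^\sharp,w_i)=B(v_i,w^\sharp)=0$. All
$B(v^\sharp,w^\sharp)$ vanish at $\zeta=0$. Suppose that they are not all
identically zero, and let $\zeta^a$, $a\ge1$, be the highest power dividing all
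of them.

We have $B(v^\sharp,w)=B(v^\sharp,w^\sharp)=B(v,w^\sharp)$. So the functionals
$B(v^\sharp,\cdot)$ and $B(\cdot,w^\sharp)|_{V_\zeta}$ are divisible by
$\zeta^a$, on $K$-finite vectors and hence on smooth vectors. Apply Lemma
\ref{idem} to $\alpha v^\sharp$ and $\alpha w^\sharp$, expanded in $\zeta$ to
order $2a$. The left side is divisible by $\zeta^{2a}$ for every $T$, and so
is its uniform limit. Thus $\zeta^{2a}$ divides all $B(v^\sharp,w^\sharp)$, a
contradiction. The rank is therefore constant. The $v_i$ give a basis of the
quotient, in which the Hecke algebra acts by matrices holomorphic in $\zeta$.
\end{proof}

By (1), $V\mapsto[Q_{\xi,\eta}(V)]$ is induced by a linear map on the
Grothendieck group of $G$ at real infinitesimal characters.

\section{The branching of unitary representations of $G$ under $H$}

The Grothendieck group just mentioned has a basis of standard modules
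\begin{equation}\label{standard}
X=\chi_1\times\dots\times\chi_k\rtimes\pi_0 ,
\end{equation}
where the exponents $s(\chi_i)$ are real and positive, and $\pi_0$ is
irreducible and tempered with real infinitesimal character. The
\emph{Langlands exponents} of an irreducible $\pi$ are the $s(\chi_i)$ of its
own standard module. Define $\cR_d$ by \eqref{rule} and linearity. Then
$\cR_d(\pi)$ is a formal integral combination of irreducible representations
of $H_d$, finite at each infinitesimal character. Let $\cR_d^{\rm sr}(\pi)$ be
its semiregular part.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible unitary representation of $U(p,q)$ with real
infinitesimal character.

\noindent A.) Each $\cR_d^{\rm sr}(\pi)$ is a sum of distinct irreducible
unitary representations of $H_d$, and the semiregular part of the restriction
of $\pi$ to $U(p-1,q)$ is unitarily equivalent to
$$\bigoplus_{d=0}^{r}\int_{\cX_d}^\oplus\eta\rtimes\cR_d^{\rm sr}(\pi)\,d\eta .$$
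In particular, a semiregular irreducible representation is a direct summand of
$\pi|_H$ if and only if it occurs in $\cR_0(\pi)$.

\noindent B.) If no Langlands exponent of $\pi$ is an integer, this is the
whole restriction.
\end{theorem}

\begin{proof}
We claim that for $X$ as in \eqref{standard} and almost all $\eta$,
\begin{equation}\label{claim}
[Q_{\xi,\eta}(X)]=\sum_{C,\delta}m(\pi_0,\delta)\,
[\tau_C\times\eta\rtimes\delta],
\end{equation}
summed over the terms of \eqref{rule} with coordinates $\xi$. Granting this,
Proposition \ref{additive}(1) shows that $[Q_{\xi,\eta}(\pi)]$ is induced from
$\eta$ and the part of $\cR_d(\pi)$ with infinitesimal character $\xi$. By
Corollary \ref{unitary}, $Q_{\xi,\eta}(\pi)$ is unitary, hence determined by
its class. It is multiplicity free by \cite{SuZ}. With \S2(a) this proves A.

To prove \eqref{claim}, embed $\pi_0$ in a minimal principal series $I''$ of
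$G_k$. The coordinates of $\pi_0$ lie in $\half\Z$, so the exponents $\nu_0''$
of $I''$ are integers. Let the exponents $\nu'$ of $\chi_1,\dots,\chi_k$ vary.
We obtain a family of submodules $X_{\nu'}\subset I_{(\nu',\nu_0'')}$. By
Proposition \ref{additive}(2), it suffices to treat real generic $\nu'$.

Write $\xi=\xi'\cup\xi''$, where $\xi''$ consists of the elements in
$\half\Z$. Both sides of \eqref{claim} vanish unless $\xi'$ is the set of
coordinates of a system of chains $C$ in $\chi_1,\dots,\chi_k$, and then $C$ is
unique. Consider $B_{\xi'',\eta'}$ for $\eta'\in\cX_{d+|C|}$. By
\eqref{group} and Propositions \ref{mero} and \ref{local}, its restriction to
$\nu''=\nu_0''$ is meromorphic in $\nu'$ and in the exponents of $\eta'$. It is
rapidly decreasing in vertical strips. Its poles involving $\eta'$ lie at
integer exponents, or are simple poles at the descendants of classes
$1,\dots,k$ and their reflections. Up to a constant, $B_{\xi,\eta}$ is its
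residue at $\eta'=(C,\eta)$.

For $\nu'$ near $0$, the coefficients $F_{v,w}$ of $X_{\nu'}$ are Schwartz
functions on $H$. The uniqueness in Proposition \ref{local} and
\eqref{planch} give, on $X_{\nu'}$,
\begin{equation}\label{small}
B_{\xi'',\eta'}(v,w)=\sum_\delta\tr\widehat F_{v,w}(\eta'\rtimes\delta)\,
\mu(\eta'\rtimes\delta),
\end{equation}
summed over the discrete series with infinitesimal character $\xi''$. Take
$\nu'$ imaginary, use Theorem \ref{temp}, and continue analytically. We find
that for generic $(\nu',\eta')$ the module $X_{\nu'}/\ker B_{\xi'',\eta'}$ has
class $\sum_\delta m(\pi_0,\delta)[\eta'\rtimes\delta]$. So \eqref{claim}
follows by continuity of characters, once we know that the rank on each
$K_H$-type does not drop on passing to the residue.

Choose a composition series of $I''$ which begins with $\pi_0$. It induces a
filtration of $I=I_{(\nu',\nu_0'')}$ which begins with $X_{\nu'}$. On each
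graded piece the rank of the residue $B_{\xi,\eta}$ is at most the generic rank
of $B_{\xi'',\eta'}$, because the poles are simple. Both ranks are additive, by
Proposition \ref{additive}(1). On $I$ itself they are equal. Indeed, by
Propositions \ref{additive}(2) and \ref{generic}, both quotients of $I$ have
the $K_H$-types of
$$
\sum_{C'',\delta}m(\pi_c,\delta)\,
[\tau_{C}\times\tau_{C''}\times\eta\rtimes\delta],
$$
where $(C'',\delta)$ runs through the index set of \eqref{group} for $\xi''$.
Hence the ranks are equal on every graded piece, in particular on $X_{\nu'}$.
This proves \eqref{claim}.

For B, realize $\pi$ as a subquotient of its standard module $X_{\nu_0'}$. By
\eqref{small}, for $\nu'$ near $0$ and $\psi\in\cA$,
$$
\la\psi v,w\ra=\sum_{\xi''}\int\psi(\xi'',\eta')B_{\xi'',\eta'}(v,w)\,d\eta' ,
$$
where $\xi''$ runs through infinitesimal characters of discrete series.
Formula \eqref{small} also shows that on $X_{\nu'}$ the integrand has no pole
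along $s(\eta_j')=0$. Continue this identity in $\nu'$ as in \eqref{residue},
and take the constant term at $\nu_0'$ as in Proposition \ref{local}. No entry
of $\nu_0'$ is an integer, so no pole approaches the contours, and no
coordinate of a descendant lies in $\half\Z$.

It follows that the spectral measure $D_{v,w}$ is carried by sets $S(\xi)$ with
$\xi$ semiregular. Test it on functions which, near its support, depend only on
the coordinates close to $\half\Z+i\R$. We see that on each $S(\xi)$ it has a
density in $\eta$ which is continuous up to the hyperplanes $s(\eta_j)=0$. The
points of $S(\xi)$ which are not semiregular lie on these hyperplanes, so they
have measure zero.
\end{proof}

\section{Explicit discrete components of complementary series}

For a complementary series which is a full standard module no character
computation is needed.

\begin{corollary}\label{compl}
Suppose that $\pi=\chi_1\times\dots\times\chi_k\rtimes\pi_0$ as in
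\eqref{standard} is irreducible and unitary, and that no $s(\chi_i)$ is an
integer. Then
$$
\pi|_H\cong\bigoplus_C\ \bigoplus_{d,\delta}m(\pi_0,\delta)
\int_{\cX_d}^\oplus(\tau_C\times\eta\rtimes\delta)^{\rm ss}\,d\eta ,
$$
where $C$ runs through the systems of chains and ${\rm ss}$ denotes
semisimplification.
\end{corollary}

Take first the spherical complementary series
$[\frac\nu2,-\frac\nu2]\rtimes1$ of $U(p,1)$, with $0<\nu<p$ and
$\nu\notin\Z$. Its non-tempered components are
$$
\Bigl[\frac{\nu-1}2-i,\ -\frac{\nu-1}2+j\Bigr]\rtimes1,\qquad
i,j\ge0,\quad i+j<\nu-1 .
$$
With $\mu=p-\nu$, those with $i=j$ are the representations $\pi_{\mu+2j}$ of
\cite[Theorem 5.1 B]{SZ}.

Next let $G=U(p,2)$ and
$\pi=[\frac\nu2,-\frac\nu2]\times[0,0]\rtimes1$, with $2<\nu<p-1$ and
$\nu\notin\Z$. This spherical representation is unitarily induced from a
complementary series of $U(p-1,1)$, and has only one positive Langlands
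exponent. Its restriction nevertheless contains the direct summand
$[x_1,y_1]\times[x_2,y_2]\rtimes1$, which has two positive exponents, for each
chain of length two. For $2<\nu<3$ there is exactly one such summand, namely
$$
\Bigl[\frac{\nu-3}2,\frac{1-\nu}2\Bigr]\times
\Bigl[\frac{\nu-1}2,\frac{3-\nu}2\Bigr]\rtimes1 .
$$

Finally we illustrate the cancellations in Theorem \ref{main} by the trivial
representation of $U(2,1)$. Write $(c)$ for the character $z^c$ of $U(1)$, and
let $D_1,D_2,D_3$ be the discrete series with infinitesimal character
$(1,0,-1)$. Then
$$
1=[1,-1]\rtimes(0)-[1,0]\rtimes(-1)-[0,-1]\rtimes(1)+D_1+D_2+D_3 .
$$
The only non-empty chain is $[\half,-\half]$, in the first term. It contributes
$1+\delta^++\delta^-$, where $\delta^\pm$ are the discrete series of $U(1,1)$
with infinitesimal character $(\half,-\half)$. At this infinitesimal character
the empty chains contribute $-\delta^+-\delta^-$, from the second and third
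terms. What remains is the trivial representation of $U(1,1)$.

\end{document}
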